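\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title{Valuations, standard bases and the Bieri--Groves theorem for polycyclic groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}

This paper extends the polyhedrality theorem of Bieri and Groves from abelian groups to all polycyclic groups. We begin with the two sets whose shape is in question.

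Let $G$ be a finitely generated group. A \emph{character} of $G$ is a homomorphism $\chi:G\to\R$, and $G_\chi$ denotes the monoid $\{\chi\geqslant0\}$. A non-zero character is \emph{exceptional} if $G_\chi$ spans a disconnected subgraph of the Cayley graph of $G$. This does not depend on the finite generating set. We write $\E(G)$ for the set of exceptional characters. The rays outside $\E(G)$ form the Bieri--Neumann--Strebel invariant $\Sigma^1(G)$ ([BNS], [St2]; see [Bro] for a description by actions on trees).

Now let $M$ be a non-zero finitely generated module over a finitely generated group $Q$. Its \emph{Bieri--Strebel cone} $\Delta(M)$ consists of $0$ and of the characters $\chi$ of $Q$ such that $M$ is not finitely generated over $\Z Q_\chi$ ([BS1], [St1]).

Call a set of characters a \emph{rational polyhedral cone} if it is a finite union of sets, each defined by finitely many inequalities $\chi(g)\geqslant0$. R. Bieri and J. Groves proved in 1984 that $\Delta(M)$ is a rational polyhedral cone when $Q$ is abelian [BG]. It follows that $\E(G)\cup\{0\}$ is one when $G$ is metabelian, or more generally nilpotent-by-abelian-by-finite (see [BS2], [BNS]). Polyhedrality is known for several classes of non-soluble groups [Ki], but there are finitely presented groups with isolated irrational exceptional rays [BNS].

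Since P. Hall [Ha1], [Ha2], finiteness theorems on metabelian groups have been extended by allowing $Q$ to be polycyclic, and the problem is whether this can be done for the theorem of Bieri and Groves. The general properties of $\Delta(M)$ for polycyclic $Q$ are due to R. Strebel [St1]. C. Brookes and J. Groves, in their work on modules over nilpotent groups, studied the analogous cone for a crossed product of a \emph{division ring} by a free abelian group, and proved partial polyhedrality results ([BrG1], [BrG2]). S. Wadsley then established polyhedrality for all such crossed products [Wa]. These rings arise by localizing group rings of nilpotent groups, above all of class two. To our knowledge, the problem has remained open for polycyclic groups, and even for nilpotent groups of arbitrary class. We solve it.

\paragraph{Theorem}
\emph{Let $Q$ be a virtually polycyclic group.}
\begin{enumerate}
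\item \emph{For every finitely generated $\Z Q$-module $M$, the set $\Delta(M)$ is a rational polyhedral cone. It can be computed from finite presentations of $Q$ and $M$.}
\item \emph{If a finitely generated group $G$ has a nilpotent normal subgroup with quotient $Q$, then $\E(G)\cup\{0\}$ is a rational polyhedral cone.}
\end{enumerate}

\paragraph{Remarks}
a) The second statement applies to all finitely generated metanilpotent groups and to all finitely generated abelian-by-polycyclic groups. It does not extend to soluble groups of derived length three. For these, the exceptional rays in a rational subspace can form an arbitrary closed set (Theorem \ref{three}).

b) The proof in [BG] describes $\Delta(M)$ by the valuations of finitely many fields, attached to the prime ideals over the annihilator of $M$. For non-abelian $Q$ the annihilator does not determine $\Delta(M)$, and localizing to a division ring loses information (Example \ref{heis}). We show instead that a submodule of a free module has one finite generating set which is adapted to the valuations of all characters at once (Theorem \ref{basis}). This holds for crossed products over an arbitrary noetherian ring, so Wadsley's polyhedrality theorem is a special case.

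c) We also show that $\Delta(M/pM)=\Delta(M\otimes\Q)$ for almost all primes $p$, and that the Novikov homology of a polycyclic covering of a finite complex is supported, in each degree, on a rational polyhedral cone.

\medskip

Section 2 expresses $\Delta(M)$ in terms of initial forms. Section 3 contains the finiteness theorem and its consequences for modules. Section 4 deals with the exceptional characters of soluble groups.

\section{From a valuation on a ring to a cone of characters.}

\subsection{Crossed products.}

All modules are left modules, and noetherian means left noetherian. Put $A=\Z^n$ and $A^*=\Hom(A,\R)$.

\begin{definition}
A \emph{crossed product} $S=R*A$ is a graded ring $S=\bigoplus_{a\in A}S_a$ such that $S_0=R$ and every $S_a$ contains a unit of $S$.
\end{definition}

The ring $R$ may be non-commutative and may have zero divisors.

\begin{example}\label{groupring}
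Let $Q$ be a finitely generated group, $A$ its largest torsion-free abelian quotient, and $K$ the kernel of $Q\to A$. Let $k$ be $\Z$ or a field. Then $kQ=kK*A$ and $A^*=\Hom(Q,\R)$. If $Q$ is virtually polycyclic, so is $K$, and $kK$ is noetherian by Hall's theorem ([Ha1], [MR, 1.5.12]).
\end{example}

Choose a unit $x_i\in S$ whose degree is the $i$-th basis vector of $A$. Let $P_i$ be the sum of the $S_a$ with $a\in\N^i\times\{0\}$, and put $S^+=P_n$. Conjugation by $x_i$ is an automorphism of $P_{i-1}$, and $P_i=\bigoplus_{j\geqslant0}P_{i-1}x_i^j$ is the corresponding skew polynomial ring. Thus, if $R$ is noetherian, so is $S^+$, by the Hilbert basis theorem for skew polynomial rings [MR, 1.2.9]. So is $S$, which is an iterated skew Laurent extension of $R$ [MR, 1.4.5].

\subsection{Initial forms: the Bieri--Strebel cone.}

In this subsection $R$ is arbitrary. Let $F=S^r$, with basis $e_1,\dots,e_r$ placed in degree $0$. Write $f=\sum f_a$ for the decomposition of $f\in F$ into homogeneous components. Given $\chi\in A^*$, we call $\chi(a)$ the \emph{weight} of $f_a$. For $f\neq0$ put
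\[
v_\chi(f)=\min\{\chi(a): f_a\neq0\},\qquad
\ini_\chi f=\sum_{\chi(a)=v_\chi(f)}f_a ,
\]
and put $v_\chi(0)=+\infty$. The same notation is used in $S$. The valuation $v_\chi$ is ultrametric and satisfies $v_\chi(sf)\geqslant v_\chi(s)+v_\chi(f)$, with equality if $s$ is a homogeneous unit. Let $S_\chi$ be the subring $\{v_\chi\geqslant0\}$ of $S$.

For a submodule $I\subset F$, let $\ini_\chi I$ be the submodule generated by the initial forms $\ini_\chi f$ of the non-zero elements of $I$. We note that
\begin{equation}\label{pure}
\text{a non-zero $h\in\ini_\chi I$ of a single weight equals $\ini_\chi f$ for some $f\in I$.}
\end{equation}
Indeed, write $h=\sum s_j\ini_\chi f_j$ with homogeneous $s_j$, discard the summands of the wrong weight, and take $f=\sum s_jf_j$.

The next lemma is the usual criterion of Bieri and Strebel ([BS1], [St1], [BrG2]).

\begin{lemma}\label{crit}
Let $M=F/I$ and $\chi\neq0$. The following are equivalent:
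\begin{enumerate}
\item[(i)] $\ini_\chi I=F$;
\item[(ii)] each $e_i$ is congruent modulo $I$ to an element $h_i$ with $v_\chi(h_i)>0$;
\item[(iii)] $M$ is finitely generated over $S_\chi$.
\end{enumerate}
In this case the images of the $e_i$ generate $M$ over $S_\chi$.
\end{lemma}

\begin{proof}
By (\ref{pure}), both (i) and (ii) say that each $e_i$ is the initial form of an element of $I$.

Let $M_t$ be the image in $M$ of $\{v_\chi\geqslant t\}$. If (ii) holds, choose $\varepsilon>0$ with all $v_\chi(h_i)\geqslant\varepsilon$. Replacing $e_i$ by $h_i$ gives $M_t=M_{t+\varepsilon}$ for all $t$. Hence $M=M_0$, which proves (iii) and the last assertion. If (iii) holds, then $M=M_t$ for some $t$. Multiplying by a homogeneous unit of large weight gives $M=M_1$, whence (ii).
\end{proof}

\begin{definition}
For $M=F/I$, let $\Delta(M)=\{\chi\in A^*:\ini_\chi I\neq F\}$.
\end{definition}

This set contains $0$ if and only if $M\ne0$. By (iii) it depends only on $M$, and for group rings it is the cone of the introduction. It is closed, because (ii) is an open condition on $\chi$.

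\begin{example}\label{heis}
Let $H$ be the integral Heisenberg group, with its two standard generators $x,y$, and let $M=\Z H/\Z H(x-1)=\Z[H/\langle x\rangle]$. If $\chi(x)\neq0$, then $\ini_\chi(x-1)$ is a unit. If $\chi(x)=0$, the left ideal $\Z H(x-1)$ is its own initial module. So $\Delta(M)$ is the line $\chi(x)=0$. The stabilizers of the cosets $y^j\langle x\rangle$ intersect pairwise trivially, so the annihilator of $M$ is $0$. Exchanging $x$ and $y$ changes the cone, but not the annihilator.

The effect of localization is visible already for $Q=\Z$ acting on $M=\Z[1/2]$ by powers of $2$. Here $\Delta(M)$ is a half-line, while the $\Q Q$-module $M\otimes\Q$ has cone $\{0\}$.
\end{example}

\section{Noetherian crossed products.}

Throughout this section $S=R*A$ with $R$ noetherian.

\subsection{A standard basis for all characters.}

\begin{theorem}\label{basis}
Every submodule $I\subset S^r$ contains a finite set $B$ of non-zero elements with the following property. For every $\chi\in A^*$ and every $f\in I$, one can write
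\[
f=\sum_{b\in B}s_b\,b,\qquad s_b\in S,\qquad v_\chi(s_b)+v_\chi(b)\geqslant v_\chi(f)\quad\text{for all } b\in B .
\]
\end{theorem}

We call such a set a \emph{standard basis} of $I$. To construct it we first homogenize $I$, so that division terminates, and we replace characters by orders.

Let $T=S^+[\tau]$, where $\tau$ is a central variable. This ring is noetherian. It is graded by $\N^{n+1}$, with $T_{(a,j)}=S_a\tau^j$, and we put $T_w=0$ for $w\in\Z^{n+1}\setminus\N^{n+1}$. We call $w$ the \emph{multidegree}, and the sum $|w|$ of its coordinates the \emph{degree}. A \emph{form} is an element of $T$ or $T^r$ whose components all have the same degree. Only finitely many multidegrees occur in a given degree. Setting $\tau=1$ defines maps $\pi:T\to S$ and $\pi:T^r\to S^r$. They send the non-zero components of a form to non-zero components with distinct $A$-degrees.

Choose finitely many non-zero generators $f_j$ of $I$. After multiplying them by homogeneous units, we have $f_j=\pi(\tilde f_j)$ for some forms $\tilde f_j\in T^r$. Let $\tilde I$ be the $T$-module generated by the $\tilde f_j$. Then $\pi(\tilde I)\subset I$. Conversely, if $f=\sum s_jf_j$, choose a homogeneous unit $y$ with all $ys_j\in S^+$. Inserting powers of $\tau$, we get
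\begin{equation}\label{dehom}
yf=\pi(\tilde f)\quad\text{for some form }\tilde f\in\tilde I .
\end{equation}

An \emph{order} is a translation-invariant total order on $\Z^{n+1}$. The orders form a closed subset of $\{0,1\}^{\Z^{n+1}\times\Z^{n+1}}$, hence a compact space. Any finite list of strict inequalities defines an open subset of it.

Fix an order $<$. For a non-zero form $f$, let $o(f)$ be the least multidegree occurring in $f$, and call the corresponding component the \emph{lowest term} of $f$. Put $o(0)=+\infty$.

Let $\tilde B=\{b_1,\dots,b_l\}$ be a set of non-zero forms of $\tilde I$ containing the $\tilde f_j$. Put $u_i=o(b_i)$, and let $c_i$ be the lowest term of $b_i$. An \emph{expression} of a form $f\in\tilde I$ of degree $d$ is an equality $f=\sum t_ib_i$, where $t_i\in T$ is a form of degree $d-|u_i|$. Every form of $\tilde I$ has one. The \emph{level} of the expression is
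\[
\min\{w+u_i : (t_i)_w\neq0\},
\]
or $+\infty$ if all $t_i$ vanish. It is at most $o(f)$. We say that $\tilde B$ is a \emph{basis for $<$} if every form $f\in\tilde I$ has an expression of level $o(f)$. This property is preserved when $\tilde B$ is enlarged.

\begin{lemma}\label{exist}
Every order admits a basis.
\end{lemma}

\begin{proof}
As $T$ is noetherian, we can choose $\tilde B$ so that the lowest term of every non-zero form $f\in\tilde I$ lies in $\sum Tc_i$. Write this lowest term as $\sum t_ic_i$, with $t_i\in T_{o(f)-u_i}$. Then $f'=f-\sum t_ib_i$ is a form of $\tilde I$ of the same degree, and $o(f')>o(f)$. Repeat with $f'$. We reach $0$ after finitely many steps, and obtain an expression of $f$ of level $o(f)$.
\end{proof}

A \emph{syzygy} is an element $\sigma\in T^l$ with $\sum\sigma_ic_i=0$. It has multidegree $w$ if $\sigma_i\in T_{w-u_i}$ for all $i$. The syzygies form a multigraded submodule of $T^l$. It is therefore generated by finitely many syzygies $\sigma^1,\dots,\sigma^m$, of multidegrees $w_1,\dots,w_m$. Put $g_j=\sum_i\sigma^j_ib_i$. This is a form of $\tilde I$ of degree $|w_j|$, and $o(g_j)>w_j$.

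\begin{lemma}\label{buch}
The set $\tilde B$ is a basis for $<$ if and only if each $g_j$ has an expression $g_j=\sum_i\rho^j_ib_i$ of level $>w_j$.
\end{lemma}

\begin{proof}
The condition is necessary because $o(g_j)>w_j$. Suppose that it holds, and let $f\in\tilde I$ be a non-zero form. The levels of its expressions lie in a finite set, so there is an expression $f=\sum t_ib_i$ of maximal level $\mu$.

Assume that $\mu<o(f)$, and put $\sigma_i=(t_i)_{\mu-u_i}$. The component of $f$ of multidegree $\mu$ is $\sum\sigma_ic_i$, and it vanishes. So $\sigma$ is a syzygy of multidegree $\mu$, and $\sigma=\sum_jh_j\sigma^j$ with $h_j\in T_{\mu-w_j}$. Therefore $\sum_i\sigma_ib_i=\sum_jh_jg_j$, and
\[
f=\sum_i\Bigl(t_i-\sigma_i+\sum_jh_j\rho^j_i\Bigr)b_i .
\]
If $w$ occurs in $t_i-\sigma_i$, then $w+u_i>\mu$. If $w$ occurs in $h_j\rho_i^j$, then $w+u_i>(\mu-w_j)+w_j=\mu$. The new expression has level $>\mu$, a contradiction.
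\end{proof}

\begin{lemma}\label{univ}
Some finite set $\tilde B$ is a basis for every order.
\end{lemma}

\begin{proof}
Let $\tilde B$ be a basis for $<$, and choose $\sigma^j$ and $\rho^j$ as above. Consider the orders $<'$ such that
\begin{itemize}
\item $u_i<'u$ for every other multidegree $u$ occurring in $b_i$;
\item $w_j<'w+u_i$ whenever $(\rho^j_i)_w\neq0$.
\end{itemize}
These finitely many inequalities define a neighbourhood of $<$. For an order in this neighbourhood the lowest terms $c_i$ are unchanged, hence so are the syzygies, and Lemma \ref{buch} shows that $\tilde B$ is still a basis. By Lemma \ref{exist}, such neighbourhoods cover the space of orders. Take a finite subcover, and the union of the corresponding bases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{basis}]
Let $\tilde B$ be a basis for every order, and put $B=\pi(\tilde B)$. Given $\chi$, extend it to $\Z^{n+1}$ by $\chi(a,j)=\chi(a)$. Order $\Z^{n+1}$ by the value of $\chi$, breaking ties lexicographically. Then $v_\chi(\pi g)=\chi(o(g))$ for every non-zero form $g$.

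Let $f\in I$ be non-zero, and write $yf=\pi(\tilde f)$ as in (\ref{dehom}). Choose an expression $\tilde f=\sum t_ib_i$ of level $o(\tilde f)$. Whenever $t_i\neq0$ we have $o(t_i)+u_i\geqslant o(\tilde f)$, and so
\[
v_\chi(\pi t_i)+v_\chi(\pi b_i)\geqslant v_\chi(yf).
\]
Thus $f=\sum y^{-1}\pi(t_i)\,\pi(b_i)$ has the required form.
\end{proof}

\begin{remark}
The ingredients come from the theory of Gr\"obner bases. Lemma \ref{buch} is Buchberger's criterion, in the version with syzygies which is used over commutative noetherian coefficient rings [AL, ch.~4]. The compactness argument is the one by which N. Schwartz [Sc] and A. Sikora [Si] construct universal Gr\"obner bases in polynomial rings over a field. R. Boldini applied it to Weyl algebras [Bo]. The decomposition in the next theorem is an analogue of the Gr\"obner fan [MoR]. For abelian $Q$, universal Gr\"obner bases were used to compute $\Delta(M)$ in [ELMW].
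\end{remark}

\subsection{The cone of a finitely generated module.}

\begin{theorem}\label{poly}
Let $I\subset F=S^r$ be a submodule and $M=F/I$. There is a partition of $A^*$ into finitely many relatively open convex rational polyhedral cones, on each of which $\ini_\chi I$ is constant. The set $\Delta(M)$ is a rational polyhedral cone.
\end{theorem}

\begin{proof}
Let $B$ be a standard basis of $I$. For $f\neq0$ in $I$, take the part of weight $v_\chi(f)$ in the equality of Theorem \ref{basis}. We get $\ini_\chi f=\sum(\ini_\chi s_b)(\ini_\chi b)$, where the sum runs over the $b$ with $v_\chi(s_b)+v_\chi(b)=v_\chi(f)$. So, for every $\chi$,
\begin{equation}\label{gen}
\ini_\chi I=\sum_{b\in B}S\,\ini_\chi b .
\end{equation}
Consider the hyperplanes $\chi(a)=\chi(a')$, where $a\neq a'$ occur in the same element of $B$. They cut $A^*$ into finitely many relatively open cells. On each cell all the $\ini_\chi b$ are constant, hence so is $\ini_\chi I$. Thus $\Delta(M)$ is a union of cells. Being closed, it is the union of their closures.
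\end{proof}

By Example \ref{groupring}, this applies to $\Z Q$, $\Q Q$ and $\F_pQ$ when $Q$ is virtually polycyclic. The next statement completes the first part of the main theorem.

\begin{proposition}\label{algo}
There is an algorithm which, given finite presentations of a virtually polycyclic group $Q$ and of a $\Z Q$-module $M$, computes inequalities defining $\Delta(M)$.
\end{proposition}

\begin{proof}
We use two known results. In a virtually polycyclic group one can compute kernels, compute presentations of finitely generated subgroups, and decide membership in them [BCRS]. Given finitely many vectors in a free module of finite rank over the integral group ring of such a group, one can decide membership in their span and compute generators for their relations [BCM]. So we can compute in $R=\Z K$, in $S$ and in $T$. The forms of a given degree in $T^r$ make up a free $R$-module with an explicit finite basis.

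We claim that one can decide whether a given set $\tilde B$ is a basis for every order. Let $D$ be the sum of the degrees of the $b_i$. Fix an order. For a non-empty subset $P\subset\{1,\dots,l\}$, let $u_P$ be the coordinatewise maximum of the $u_i$ with $i\in P$. Then $|u_P|\leqslant D$.

Let $\sigma\ne0$ be a syzygy of multidegree $w$, and put $P=\{i:w-u_i\in\N^{n+1}\}$. Let $y\in T_{w-u_P}$ be the product of a homogeneous unit of $S$ and a power of $\tau$. We have $T_{w-u_i}=yT_{u_P-u_i}$ for $i\in P$, and multiplication by $y$ is injective on $T^r$. Hence $\sigma=y\sigma'$ for a syzygy $\sigma'$ of multidegree $u_P$. So the syzygies are generated in the multidegrees $u_P$. In each of these they are the $R$-linear relations among finitely many explicit vectors.

We can therefore compute generators $\sigma^j$ with $|w_j|\leqslant D$. The condition of Lemma \ref{buch} asks whether $g_j$ lies in the sum of the cyclic $R$-modules $T_wb_i$ with $|w+u_i|=|w_j|$ and $w+u_i>w_j$. This is decidable. The whole test depends only on the ordering of the finite set $\{u\in\N^{n+1}:|u|\leqslant D\}$. An ordering of this set comes from an order if and only if it comes from a linear form, so linear programming lists the orderings to be tested. This proves the claim.

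Now enumerate the finite sets $\tilde B$ until one passes the test, which happens by Lemma \ref{univ}. We obtain a standard basis, and with it the cells of Theorem \ref{poly}. By (\ref{gen}), a cell lies outside $\Delta(M)$ exactly when each $e_i$ belongs to the span of the corresponding $\ini_\chi b$. This is again decidable.
\end{proof}

\subsection{Reduction modulo $p$ and Novikov homology.}

\begin{proposition}
Let $Q$ be virtually polycyclic and $M$ a finitely generated $\Z Q$-module. For all but finitely many primes $p$, the $\F_pQ$-module $M/pM$ and the $\Q Q$-module $M\otimes\Q$ have the same cone.
\end{proposition}

\begin{proof}
Write $M=F/I$ and $V_\chi=F/\ini_\chi I$. By a theorem of Hall [Ha2], a finitely generated $\Z Q$-module $V$ contains a free abelian subgroup $V^0$ such that $V/V^0$ is a torsion group involving only finitely many primes. For any other prime $p$, the group $V$ has no $p$-torsion and $V/pV\simeq V^0/pV^0$. In particular $V/pV=0$ if and only if $V\otimes\Q=0$. By Theorem \ref{poly} there are only finitely many modules $V_\chi$, so almost every $p$ has these properties for all of them. Fix such a $p$.

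Both cones are rational polyhedral, so it is enough to compare their integral points. Let $\chi$ take values in $\Z$. Clearly $\ini_\chi(I\otimes\Q)=(\ini_\chi I)\otimes\Q$, so $\chi\in\Delta(M\otimes\Q)$ if and only if $V_\chi\otimes\Q\neq0$. Denote reduction modulo $pF$ by a bar. It remains to show that $\ini_\chi\bar I$ is the reduction of $\ini_\chi I$, for then $\chi\in\Delta(M/pM)$ if and only if $V_\chi/pV_\chi\neq0$.

The reduction of $\ini_\chi f$ is either $0$ or $\ini_\chi\bar f$, which gives one inclusion. For the other, let $f\in I$ with $\bar f\neq0$. If $v_\chi(f)<v_\chi(\bar f)$, then $\ini_\chi f=ph$ for some $h\in F$. As $V_\chi$ has no $p$-torsion, $h\in\ini_\chi I$, and by (\ref{pure}) we have $h=\ini_\chi g$ with $g\in I$. Replacing $f$ by $f-pg$ leaves $\bar f$ unchanged and raises $v_\chi(f)$ by at least $1$. After finitely many steps $v_\chi(f)=v_\chi(\bar f)$, and $\ini_\chi\bar f$ is the reduction of $\ini_\chi f$.
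\end{proof}

For $\chi\neq0$, the \emph{Novikov ring} $\widehat S_\chi$ consists of the series $\sum s_a$ which have finitely many non-zero terms below any given weight. The valuation $v_\chi$ extends to it, and a series of elements of $S$ converges in $\widehat S_\chi$ if their valuations tend to $+\infty$.

\begin{proposition}\label{nov}
Let $C$ be a complex of finitely generated free $S$-modules, for instance the cellular chain complex of a regular covering of a finite complex with virtually polycyclic deck group. For each $i$, the characters $\chi\neq0$ with $H_i(\widehat S_\chi\otimes_SC)\neq0$ are the non-zero points of the rational polyhedral cone $\Delta(H_i(C))$.
\end{proposition}

\begin{proof}
Let $d$ be a homomorphism between finitely generated free modules. Choose preimages for the elements of a standard basis of its image. Theorem \ref{basis} then gives a constant $c$ such that every $z$ in the image has a preimage of valuation at least $v_\chi(z)-c$.

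Let $F_2\xrightarrow{d'}F_1\xrightarrow{d}F_0$ be an exact sequence of finitely generated free modules, and let $z\in\widehat S_\chi\otimes F_1$ satisfy $dz=0$. Write $z=\lim z_k$ with $z_k\in F_1$. Since $dz_k\to0$, we can correct the $z_k$ by elements tending to $0$, so that $dz_k=0$. Then $z_0=d'y$ and $z_{k+1}-z_k=d'y_k$ with $y_k\to0$, and $z=d'(y+\sum y_k)$. So tensoring with $\widehat S_\chi$ preserves such exact sequences. Every finitely generated $S$-module has a resolution by finitely generated free modules, so $\widehat S_\chi$ is flat. Therefore $H_i(\widehat S_\chi\otimes C)=\widehat S_\chi\otimes H_i(C)$.

Finally, for $M=F/I$, the vanishing of $\widehat S_\chi\otimes M$ is equivalent to condition (ii) of Lemma \ref{crit}. Indeed, under (ii) the matrix with rows $e_i-h_i\in I$ is inverted over $\widehat S_\chi$ by a geometric series. Conversely, if $e_i=\sum s_jf_j$ with $s_j\in\widehat S_\chi$ and $f_j\in I$, truncating the $s_j$ at a large weight gives (ii).
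\end{proof}

\section{Exceptional characters of soluble groups.}

\subsection{From the Cayley graph to a module.}

The Cayley graph of $G$ for a finite generating set $X$ has edges $(g,gx)$, with $x\in X$. We shall use the following theorem ([BNS], see also [St2]).

\begin{theorem}[Bieri--Neumann--Strebel]\label{bns}
Let $G$ be finitely generated, and let $K$ be a subgroup containing $[G,G]$. Then $K$ is finitely generated if and only if no exceptional character vanishes on $K$.
\end{theorem}

In particular, a virtually polycyclic group has no exceptional character.

Let $N$ be a nilpotent normal subgroup of a finitely generated group $G$. Put $Q=G/N$ and $M=N/[N,N]$, with $Q$ acting on $M$ by $g\cdot n=gng^{-1}$. Characters of $Q$ are regarded as characters of $G$.

The quotient $Y$ of the Cayley graph of $G$ by $N$ is a Cayley graph of $Q$, possibly with loops and multiple edges. The surjection $\pi_1(Y)\to N$ induces a surjection of $\Z Q$-modules $H_1(Y)\to M$. Moreover $H_1(Y)$ is the submodule of cycles in the module $(\Z Q)^X$ of $1$-chains. So $M$ is finitely generated if $Q$ is virtually polycyclic.

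For abelian $Q$ the following reduction is classical ([BS2], [BNS]).

\begin{proposition}\label{reduce}
Suppose that $M$ is finitely generated over $\Z Q$. Let $\chi$ be a non-zero character of $Q$ which is not in $\E(Q)$.
\begin{enumerate}
\item If $\chi\notin\Delta(M)$, then $\chi\notin\E(G)$.
\item The converse holds if $Q$ is virtually polycyclic, or if $N=M$ and $G=M\rtimes Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Choose $n_1,\dots,n_r\in N$ whose images generate $M$ over $\Z Q_\chi$. Join $1$ to each $n_i$ by a path, and let $c\geqslant0$ be such that $\chi\geqslant-c$ on these paths. For each $q\in Q_\chi$, choose a path from $1$ to $q$ in $Y$ on which $\chi\geqslant0$, and let $g_q\in G$ be the end of its lift starting at $1$.

The elements $g_qn_ig_q^{-1}$ generate $N$ modulo $[N,N]$. As $N$ is nilpotent, they generate $N$. Each of them is joined to $1$ by a path on which $\chi\geqslant-c$. Since $\chi$ vanishes on $N$, the same holds for their inverses and products, that is, for all elements of $N$. It then holds for all elements of $G_\chi$, because these have the form $ng_q$ with $n\in N$.

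Choose $t\in X^{\pm1}$ with $\chi(t)>0$, and $k\geqslant0$ with $k\chi(t)\geqslant c$. Given $g\in G_\chi$, join $1$ to $t^{-k}gt^k$ within $\{\chi\geqslant-c\}$, and translate this path by $t^k$. We get a path from $t^k$ to $gt^k$ in $G_\chi$. Its ends are joined to $1$ and to $g$, within $G_\chi$, by edges labelled $t$. So $\chi\notin\E(G)$.

2. Suppose that $\chi\notin\E(G)$, so that each $n\in N$ is joined to $1$ by a path in $G_\chi$.

Assume first that $Q$ is virtually polycyclic. The path projects to a cycle $z\in H_1(Y)$ with $v_\chi(z)\geqslant0$, which maps to the class of $n$. Let $B$ be a standard basis of $H_1(Y)\subset(\Z Q)^X$. For $b\in B$, choose $q_b\in Q$ with $\chi(q_b)\leqslant-v_\chi(b)$. By Theorem \ref{basis}, $z=\sum s_bb$ with $s_bq_b^{-1}\in\Z Q_\chi$. Hence the images of the finitely many cycles $q_bb$ generate $M$ over $\Z Q_\chi$.

Assume now that $G=M\rtimes Q$. Let $X$ consist of generators of $Q$ and of generators $m_i$ of the module $M$. Reading the path, we find that $n$ is a sum of elements $\pm q\cdot m_i$ with $\chi(q)\geqslant0$. So the $m_i$ generate $M$ over $\Z Q_\chi$.
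\end{proof}

\subsection{Nilpotent-by-polycyclic groups.}

We can now prove the second part of the main theorem.

\begin{theorem}\label{groups}
Let $G$ be a finitely generated group with a nilpotent normal subgroup $N$ such that $G/N$ is virtually polycyclic. Then $\E(G)\cup\{0\}$ is a rational polyhedral cone. If $N\subset[G,G]$, then $\E(G)=\Delta(N/[N,N])\setminus\{0\}$.
\end{theorem}

\begin{proof}
The subgroup $N\cap[G,G]$ is nilpotent and normal. The quotient by it embeds in $G/N\times G/[G,G]$, so it is virtually polycyclic. We may thus assume that $N\subset[G,G]$. Then every character of $G$ is a character of $Q=G/N$, and $\E(Q)$ is empty. Proposition \ref{reduce} gives the formula, and Theorem \ref{poly} gives polyhedrality.
\end{proof}

\begin{corollary}\label{corank}
Let $G$ be as in Theorem \ref{groups}, and let $K$ be a subgroup containing $[G,G]$. If $K$ is not finitely generated, there is a homomorphism $G\to\Z$ whose kernel contains $K$ and is not finitely generated.
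\end{corollary}

\begin{proof}
The characters vanishing on $K$ form a rational subspace, which meets $\E(G)$ by Theorem \ref{bns}. By Theorem \ref{groups} the intersection contains an integral character. Apply Theorem \ref{bns} to its kernel.
\end{proof}

\subsection{Groups of derived length three.}

We end by showing that the polycyclic quotient cannot be replaced by a metabelian one.

\begin{theorem}\label{three}
Let $C$ be a non-empty closed subset of the unit sphere of $\Hom(\Z^n,\R)$. There exist a finitely generated soluble group $G$, of derived length at most three, and a surjection $\varphi:G\to\Z^n$ such that, for every unit vector $\xi$, the character $\xi\circ\varphi$ is exceptional if and only if $\xi\in C$.
\end{theorem}

\begin{proof}
We first realize $C$ by a module over the lamplighter group $L=(\Z/2)\wr\Z^n$. Let $\mathcal H$ be the set of half-spaces $\{a\in\Z^n:\eta(a)\leqslant t\}$, with $\eta\in C$ and $t\in\R$. It is invariant under translations. For $a\in\Z^n$, define $\delta_a:\mathcal H\to\F_3$ by $\delta_a(H)=1$ if $a\in H$, and $\delta_a(H)=0$ otherwise. Let $M_0$ be the span of the non-empty products of these functions.

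Let $b\in\Z^n$ act on $M_0$ by translation, so that $b\cdot\delta_a=\delta_{a+b}$. Let the lamp $\lambda_a\in L$ at $a$ act as multiplication by $1+\delta_a$, a function with values $\pm1$. This defines an action of $L$. As $\lambda_a-1$ is multiplication by $\delta_a$, the module $M_0$ is generated by $\delta_0$. More precisely, the images of $\delta_0$ under the elements of $L$ lying over $b$ have the same span as the products which contain $\delta_b$. By Lemma \ref{crit}, a unit vector $\xi$ lies outside $\Delta(M_0)$ if and only if
\begin{equation}\label{ideal}
\text{$\delta_0$ is a sum of products, each containing some $\delta_b$ with $\xi(b)>0$.}
\end{equation}

If $\xi\in C$, evaluation at the half-space $\{\xi\leqslant0\}$ shows that (\ref{ideal}) fails. Suppose that $\xi\notin C$. For each $\eta\in C$ there is $b\in\Z^n$ with $\xi(b)>0$ and $\eta(b)<0$. By compactness, finitely many such points $b_1,\dots,b_k$ serve for all $\eta\in C$. Every $H\in\mathcal H$ which contains $0$ then contains some $b_j$. Thus $\delta_0\prod_j(1-\delta_{b_j})=0$, and expanding gives (\ref{ideal}). So the unit vectors of $\Delta(M_0)$ are exactly the points of $C$.

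Next we embed $L$ in a metabelian group with few exceptional characters, by the construction of G. Baumslag [Ba]. Let
\[
\Lambda=\F_2[x_i^{\pm1},(1+x_i)^{-1}:1\leqslant i\leqslant n],\qquad Q=\Lambda\rtimes\Z^{2n},
\]
where the basis elements $x_i,y_i$ of $\Z^{2n}$ act as multiplication by $x_i$ and $1+x_i$. Identify $L$ with the subgroup $\F_2[x_1^{\pm1},\dots,x_n^{\pm1}]\rtimes\langle x_1,\dots,x_n\rangle$. Put
\[
M=\Z Q\otimes_{\Z L}M_0,\qquad G=M\rtimes Q .
\]
The modules $\Lambda$ and $M$ are cyclic, so $G$ is finitely generated. Its derived length is at most three. Let $\varphi$ kill $M$ and $\Lambda$, and send both $x_i$ and $y_i^{-1}$ to the $i$-th basis vector of $\Z^n$.

Let $\chi=\xi\circ\varphi$ for a unit vector $\xi$, and choose $i$ with $s=\chi(x_i)\neq0$. The element $1+x_i+y_i$ annihilates $\Lambda$. Its three terms have the distinct weights $0,s,-s$, so its initial form is a unit, and $\chi\notin\Delta(\Lambda)$. Proposition \ref{reduce}, applied to $\Lambda\subset Q$, gives $\chi\notin\E(Q)$. Applied to $M\subset G$, it then shows that $\chi\in\E(G)$ if and only if $\chi\in\Delta(M)$.

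Finally, $\chi\notin\Delta(M)$ means that $1\otimes\delta_0=h\otimes\delta_0$ for some $h\in\Z Q$ with $v_\chi(h)>0$. Projecting $M=\bigoplus_{qL}q\otimes M_0$ onto the summand $1\otimes M_0$, we may replace $h$ by its part supported in $L$. So this condition is equivalent to $\xi\notin\Delta(M_0)$, that is, to $\xi\notin C$.
\end{proof}

Taking for $C$ a Cantor set, we get a group for which $\E(G)\cup\{0\}$ is not polyhedral. Taking a single irrational direction, we see that Corollary \ref{corank} also fails in derived length three. We do not claim that these groups are finitely presented, and we do not know whether a finitely presented soluble group can have a non-polyhedral invariant.

\section{Bibliography.}

\begin{description}
\item[{[AL]}] W. Adams, P. Loustaunau, \emph{An introduction to Gr\"obner bases}. Graduate Studies in Mathematics 3, Amer. Math. Soc., 1994.

\item[{[Ba]}] G. Baumslag, A finitely presented metabelian group with a free abelian derived group of infinite rank. Proc. Amer. Math. Soc. 35 (1972), 61--62.

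\item[{[BCM]}] G. Baumslag, F. Cannonito, C. F. Miller III, Computable algebra and group embeddings. J. Algebra 69 (1981), 186--212.

\item[{[BCRS]}] G. Baumslag, F. Cannonito, D. Robinson, D. Segal, The algorithmic theory of polycyclic-by-finite groups. J. Algebra 142 (1991), 118--149.

\item[{[BG]}] R. Bieri, J. R. J. Groves, The geometry of the set of characters induced by valuations. J. Reine Angew. Math. 347 (1984), 168--195.

\item[{[BNS]}] R. Bieri, W. Neumann, R. Strebel, A geometric invariant of discrete groups. Invent. Math. 90 (1987), 451--477.

\item[{[BS1]}] R. Bieri, R. Strebel, Valuations and finitely presented metabelian groups. Proc. London Math. Soc. (3) 41 (1980), 439--464.

\item[{[BS2]}] R. Bieri, R. Strebel, A geometric invariant for nilpotent-by-abelian-by-finite groups. J. Pure Appl. Algebra 25 (1982), 1--20.

\item[{[Bo]}] R. Boldini, Universal Gr\"obner bases in Weyl algebras. arXiv:1011.5159.

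\item[{[BrG1]}] C. J. B. Brookes, J. R. J. Groves, Modules over nilpotent group rings. J. London Math. Soc. (2) 52 (1995).

\item[{[BrG2]}] C. J. B. Brookes, J. R. J. Groves, Modules over crossed products of a division ring by a free abelian group I. J. Algebra 229 (2000).

\item[{[Bro]}] K. S. Brown, Trees, valuations, and the Bieri--Neumann--Strebel invariant. Invent. Math. 90 (1987), 479--504.

\item[{[ELMW]}] M. Einsiedler, D. Lind, R. Miles, T. Ward, Expansive subdynamics for algebraic $\Z^d$-actions. Ergodic Theory Dynam. Systems 21 (2001), 1695--1729.

\item[{[Ha1]}] P. Hall, Finiteness conditions for soluble groups. Proc. London Math. Soc. (3) 4 (1954), 419--436.

\item[{[Ha2]}] P. Hall, On the finiteness of certain soluble groups. Proc. London Math. Soc. (3) 9 (1959), 595--622.

\item[{[Ki]}] D. Kielak, The Bieri--Neumann--Strebel invariants via Newton polytopes. Invent. Math. 219 (2020), 1009--1068.

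\item[{[MR]}] J. C. McConnell, J. C. Robson, \emph{Noncommutative Noetherian rings}. Graduate Studies in Mathematics 30, Amer. Math. Soc., 2001.

\item[{[MoR]}] T. Mora, L. Robbiano, The Gr\"obner fan of an ideal. J. Symbolic Comput. 6 (1988), 183--208.

\item[{[Sc]}] N. Schwartz, Stability of Gr\"obner bases. J. Pure Appl. Algebra 53 (1988), 171--186.

\item[{[Si]}] A. Sikora, Topology on the spaces of orderings of groups. Bull. London Math. Soc. 36 (2004), 519--526.

\item[{[St1]}] R. Strebel, A sufficient condition for finite presentability of abelian-by-nilpotent groups. Groups Geom. Dyn. 8 (2014), 257--283.

\item[{[St2]}] R. Strebel, Notes on the Sigma invariants. arXiv:1204.0214.

\item[{[Wa]}] S. Wadsley, Polyhedrality of the Brookes--Groves invariant for the non-commutative torus. J. Algebra 293 (2005).
\end{description}

\end{document}
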